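\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\pa}{\partial}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\les}{\lesssim}
\newcommand{\ep}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\vt}{\vartheta}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cV}{\mathcal V}
\newcommand{\nn}{\mathsf n}
\newcommand{\pf}{\noindent{\bf Proof}\quad}
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}
\title{Instability of anti-de Sitter space for the Einstein--Vlasov system in the smooth topology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle\noindent\hrulefill

{\bf Abstract:} We study the spherically symmetric Einstein--Vlasov system for particles of unit mass, with a negative cosmological constant. We construct smooth, compactly supported initial data that converge to the anti-de Sitter data with all their derivatives and whose developments contain trapped spheres. This proves the AdS instability conjecture for this system in the $C^\infty$ topology. The theorems of Moschidis \cite{M1,M2} concern massless matter and measure smallness in scale-invariant norms of low regularity.

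\noindent\hrulefill

\section{Introduction}

This paper deals with the Einstein--Vlasov (EV) system in $3+1$ dimensions with cosmological constant $-3$:
\begin{equation}\label{EV}
\begin{cases}
\mathrm{Ric}(g)-\frac12R(g)g-3g=8\pi T[F],\\
F\ \text{is constant along timelike geodesics}.
\end{cases}
\end{equation}
Here $F\ge0$ is the phase space density of particles of unit mass. The ground state of \eqref{EV} is anti-de Sitter (AdS) space.

Without a cosmological constant, small spherically symmetric solutions of the EV system disperse \cite{RR}. AdS space confines matter and radiation instead. In 2006 Dafermos--Holzegel \cite{DH} conjectured that, under reflecting boundary conditions, arbitrarily small perturbations of AdS space can form black holes; see also Anderson \cite{A}. Bizo\'n--Rostworowski \cite{BR} observed this numerically for a scalar field, starting from small multiples of a fixed smooth profile. Moschidis proved the conjecture for null dust with an inner mirror \cite{M1} and for the massless EV system \cite{M2}. His data are small in a scale-invariant norm, which does not control derivatives of the matter. At high regularity, Kehle--Moschidis \cite{KM} obtained inflation of Sobolev norms for a model wave equation on Schwarzschild--AdS; their Section 1.4.1 surveys the conjecture. We know of no proof, for any of these systems, that data small in $C^\infty$ can form a trapped sphere, nor of any instability result for massive particles. We give such a proof for \eqref{EV}.

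We first write \eqref{EV} in polar coordinates. Let $r=\tan x$ be the area radius, $0\le x<\pi/2$, and
$$
g=\frac{-A\beta^2\dd t^2+A^{-1}\dd x^2+\sin^2x\,\dd\omega^2}{\cos^2x},\qquad A=1-2m\nu,\qquad \nu=\frac{\cos^3x}{\sin x}.
$$
A particle with angular momentum $L$ and momentum $p$ conjugate to $x$ has energy and radial velocity
$$
E=\sqrt{A^2p^2+AU},\qquad v=\frac{Ap}E,\qquad\text{where } U=\frac{L^2}{\sin^2x}+\frac1{\cos^2x}.
$$
For $f=8\pi^2LF$, the system becomes
\begin{equation}\label{sys}
\begin{cases}
\pa_tf+\pa_p(\beta E)\pa_xf-\pa_x(\beta E)\pa_pf=0,\\
\pa_xm=\int Ef\,\dd p\,\dd L,&m|_{x=0}=0,\\
\pa_x\log\beta=\frac\nu A\int(1+v^2)Ef\,\dd p\,\dd L,\quad&\beta|_{x=\pi/2}=1.
\end{cases}
\end{equation}
AdS space corresponds to $f=0$. We measure data in the norms
$$
\|f\|_k=\sum_{|\alpha|\le k}\sup\,(1+|p|+L+L^{-1})^k\,|\pa^\alpha_{x,p,L}f|.
$$

\begin{theorem}\label{main}
There is a sequence of smooth, compactly supported data $f^n_0\ge0$, with spatial supports in a fixed compact subset of $(0,\pi/2)$, such that
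$$
\|f_0^n\|_k\le C_k\,n^{C_k}e^{-n}\quad\text{for every }k,
$$
and the following holds for all large $n$. The solution of \eqref{sys} is smooth up to a time $t_*\le Cn^6e^n$, and the future Cauchy development of the slice $\{t=t_*\}$ contains a trapped sphere.
\end{theorem}

\begin{remark}
By \eqref{sys}, $m$ and $\beta-1$ also tend to zero in $C^\infty$ at $t=0$. The total mass is $M_n\asymp e^{-n}$, so $t_*\les M_n^{-1}\log^6(1/M_n)$. The particles never reach infinity, and outside them the metric is Schwarzschild--AdS. Hence no boundary condition has to be imposed on the matter.
\end{remark}

\begin{remark}
The momentum supports grow with $n$, which is why we include weights in $\|\cdot\|_k$. The rest mass is used in Lemma \ref{res}. We make no claim about the massless or the vacuum equations.
\end{remark}

Our starting point is the argument of Li--Yu--Zhu \cite{LYZ} for the Camassa--Holm equation. There a tiny low-frequency function $g_n$ has an effect of order one on a fine packet $f_n$ through the transport term $g_n\pa_xf_n$, while the reaction of the packet and its self-interaction are errors. We use the same one-way coupling between coarse and fine matter. Here the transport speed is the radial speed of light, and its gradient compresses the fine matter and raises its energy.

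Several other ideas have precedents. A hierarchy of beams exchanging energy is due to Moschidis \cite{M1,M2}. Accumulation of strain over many scales appears in \cite{BL}, and amplification of a tiny layer by a coarser one in \cite{CM}. Rays gain energy exponentially in a resonantly oscillating cavity \cite{Co}. Proposition \ref{driver} resembles the confinement of concentrated vortices \cite{MP}, and Proposition \ref{trap} is a collapse criterion in the spirit of \cite{AR}. The new ingredient is a long-lived resonant shell, which makes the hierarchy small in every norm.

\medskip
\noindent\textbf{Organization of our paper.} Section 2 describes the characteristics. Section 3 recalls the local theory and proves three technical lemmas. Section 4 proves Theorem \ref{main}, in the following steps.
\begin{itemize}
\item A shell of mass $\asymp e^{-n}$, the \emph{driver}, is held together by its own gravity for $n^6e^n$ oscillations. Its orbit is chosen so that a radial light ray stays locked behind it. The ray is blue-shifted by a factor at least $e^{n^6/C}$.
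\item Along this ray we place $n^2+1$ nested beams, on scales no smaller than $e^{-Cn^5}$. The driver amplifies them, so their initial amplitudes can be as small as $e^{-n^6/C}$.
\item Each beam compresses all finer ones. This concentrates the growth in the last passage through the centre.
\item In that passage the finest beam has mass much larger than its width, and it collapses.
\end{itemize}

\section{Analysis of the characteristics}

We use the following notation.
\begin{itemize}
\item $a\les b$ means $a\le Cb$, and $a\asymp b$ means $a\les b\les a$.
\item A \emph{particle} is a characteristic in the support of $f$. Primes mark the variables of a second particle. The flow preserves both $f$ and $\dd N=f\,\dd x\,\dd p\,\dd L$.
\item $c=A\beta$, $\varrho=\int Ef\,\dd p\,\dd L$, and $\langle\phi\rangle=\mathrm{dist}(\phi,\pi\mathbb Z)$.
\end{itemize}
Solutions of \eqref{sys} satisfy $\pa_tm=-c\int vEf\,\dd p\,\dd L$. Using this, $\pa_AE=E(1+v^2)/(2A)$ and $1-v^2=AU/E^2$, we find along a particle that $\dot x=cv$ and
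\begin{align}
\dot E/E&=-\beta\nu\int(v-v')(1-vv')E'f'\,\dd p'\dd L',\label{Edot}\\
\dot v&=(1-v^2)\Big(-\frac{c\,\pa_xU}{2U}+\beta m\,\pa_x\nu+\beta\nu\int(v-v')v'E'f'\,\dd p'\dd L'\Big).\label{vdot}
\end{align}
Also, by \eqref{sys},
\begin{equation}\label{cx}
|\pa_xc|\les\beta\,x^{-1}\cos^2x\,(m/x+\varrho).
\end{equation}
Other particles are crossed at the rate $c|v-v'|f'\dd p'\dd L'$. So \eqref{Edot} is a \emph{crossing rule} (compare \cite{DT}): passing inward through $\dd N'$ raises $\log E$ by
\begin{equation}\label{cross}
\frac\nu A(1-vv')E'\,\dd N',
\end{equation}
and passing outward lowers it by the same amount.

Extend $c$ to an even $\pi$-periodic function of $x$. A \emph{ray} is a solution of $\dot\phi=c(t,\phi)$. Its position is $x=\langle\phi\rangle$ and its velocity is $v=\pm1$. It crosses each particle exactly once on each ingoing or outgoing leg. The \emph{reference ray} $X$ starts at $X(0)=-\pi/3$. The ray through $(t,\phi)$ has a \emph{label} $\Theta(t,\phi)$, its initial value minus $X(0)$, and a \emph{blue-shift} $\Lambda=\pa_\phi\Theta$. Along a ray, $\frac{\dd}{\dd t}\log\Lambda=-\pa_\phi c$. This is the equation for the momentum of a massless radial particle, so $A\Lambda$ obeys the crossing rule with $v=\pm1$.

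The next lemma attaches a phase $\phi$ to each fast particle.

\begin{lemma}\label{phase}
Let $A\ge\frac12$ and $L\ge1$, and let $b=\sqrt{1+L^2}/E$ be small. Define $\phi$ continuously along the particle by
$$
Z:=\cos2x+\frac{L^2-1}{E^2}+iv\sin2x=|Z|e^{2i\phi}.
$$
Then $v$ has the sign of $\sin2\phi$ and, with absolute constants,
\begin{gather}
x\asymp\langle\phi\rangle+b,\qquad 1-v^2\le\frac{4b^2}{\sin^22x},\qquad |x-\langle\phi\rangle|\les\frac{b^2}{b+|\sin2\phi|},\label{ph1}\\
|\dot\phi-c(t,x)|\les\beta\,b^2x^{-2}(m/x+\varrho).\label{ph2}
\end{gather}
\end{lemma}
\pf From $1-v^2=AU/E^2$ we get $x\gtrsim b$, the bound on $1-v^2$, and $|Z|=1+O(b^2)$. Hence $\cos2x=\cos2\phi+O(b^2)$, which gives the rest of \eqref{ph1}. Since $2U\cos2x+\frac12\pa_xU\sin2x=2(1-L^2)$, equation \eqref{vdot} yields
$$
\dot Z-2icZ=\frac{\dd}{\dd t}\frac{L^2-1}{E^2}+2ic(A-1)\frac{L^2-1}{E^2}+O\Big(\beta(1-v^2)\sin2x\,\big(m|\pa_x\nu|+\nu\varrho\big)\Big).
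$$
Together with \eqref{Edot}, this gives \eqref{ph2}.\qed

If the phases of two particles or rays differ by a small number $D\ge C(b+b')$, where $b=0$ for a ray, then \eqref{ph1} shows that
\begin{equation}\label{meet}
\text{they meet only where }\sin2x\asymp D,\ \text{with opposite velocities of size at least }\tfrac12.
\end{equation}
Such a meeting occurs once near each passage through the centre and once near each turn at infinity.

\section{Preliminaries}

\subsection{Local existence and extension}

We use two known results.

\begin{lemma}[\cite{RR}]\label{lwp}
Let $f_0\ge0$ be smooth and compactly supported in $\{0<x<\pi/2,\ L>0\}$, with $A>0$. Then \eqref{sys} has a unique smooth solution. It continues as long as $1/A$ and the energies of the particles stay bounded. On compact time intervals it depends continuously on $f_0$.
\end{lemma}

\begin{lemma}[\cite{DR1,DR2}]\label{ext}
Let $\xi,\eta$ be retarded and advanced null coordinates on a spherically symmetric development of compactly supported matter. Suppose that the development contains a characteristic rectangle, except possibly its future vertex. Suppose also that on this rectangle $r$ is bounded above and below by positive constants, and $r_\xi<0\le r_\eta$. Then the solution extends to a neighbourhood of the vertex.
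\end{lemma}

The papers \cite{RR,DR1} are written without a cosmological constant, and \cite{DR2} includes one. In both lemmas the matter stays in a compact range of $r>0$. There the cosmological term only changes smooth bounded coefficients, and the proofs apply regardless of its sign.

\subsection{Technical Lemmas}

In AdS space $\dot Z=2iZ$ for all particles, and the energy is $I=\sqrt{p^2+U}$. For $L>0$ and $I>1+L$, the free orbits are therefore
\begin{equation}\label{free}
\cos2x=\frac{1-L^2}{I^2}+\Big(1-\frac{2(1+L^2)}{I^2}+\frac{(1-L^2)^2}{I^4}\Big)^{1/2}\cos2(t-\theta).
\end{equation}
We write $z=(\theta,I,L)$ and $x=x(t,z)$, $v=\pa_tx$. For fixed $t$ and $L$, the variables $(\theta,I)$ are canonical. Put $\cL(x,v)=\nu(x)(1+v^2)$ and
$$
\cI(I,L)=\int_0^\pi\cL\,\dd t,\qquad \cV(t,z,z')=II'\cL(x_>,v_>),\qquad W(z,z')=\int_0^\pi\cV\,\dd t,
$$
where $>$ refers to whichever of the two orbits is outside at time $t$. We will see that $-\cV$ is the gravitational pair potential.

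\begin{lemma}\label{kernel}
There are smooth functions $\alpha,\alpha_1$ of $(t,z,z')$, $\pi$-periodic in $t$, such that
\begin{equation}\label{dec}
\cV=\tfrac12II'(\cL+\cL')-\alpha|x-x'|+\pa_t\big(\alpha_1|x-x'|\big).
\end{equation}
Thus $W=\frac12II'(\cI+\cI')-D$, where $D=\int_0^\pi\alpha|x-x'|\dd t$. For $z,z'$ near a given orbit,
$$
D\asymp|z-z'|,\qquad |(\pa_I+\pa_{I'})D|\les|z-z'|.
$$
Moreover $\nabla W$ is bounded, and it is $\frac12$-H\"older continuous away from $z=z'$.
\end{lemma}
\pf By Taylor's formula, $\cL-\cL'=\tilde\alpha(x-x')+\tilde\alpha_1\pa_t(x-x')$ with smooth coefficients. Multiplying by $\frac12II'\,\mathrm{sgn}(x-x')$ gives \eqref{dec}, with $\alpha_1=\frac12II'\tilde\alpha_1$ and $\alpha=\frac12II'(\pa_t\tilde\alpha_1-\tilde\alpha)$. On the diagonal, by \eqref{vdot},
$$
\pa_t\tilde\alpha_1-\tilde\alpha=\pa_t\pa_v\cL-\pa_x\cL=\frac{\nu}{I^2\sin x\cos x}\Big(\frac{3L^2}{\sin^2x}+\frac1{\cos^2x}\Big)>0.
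$$
The right side of \eqref{free} is a combination of $1,\cos2t,\sin2t$, whose coefficients are local coordinates for $z$. Hence $\int_0^\pi|x-x'|\dd t\asymp|z-z'|$, and
$$
|\{t\in[0,\pi]:|x-x'|\le\delta\}|\les(\delta/|z-z'|)^{1/2}.
$$
The first fact gives $D\asymp|z-z'|$. The second gives the H\"older bound, since $\nabla D$ is the integral of a function that is smooth apart from the factor $\mathrm{sgn}(x-x')$. Finally, $(\pa_I+\pa_{I'})(x-x')=O(|z-z'|)$.\qed

Take a free orbit with $\theta=0$ and the free ray $\langle t-\vt\rangle$. Let $(x_-,v_-)$ and $(x_+,v_+)$ be the states of the orbit when it meets the ingoing and the outgoing leg of the ray. Define
$$
\Omega=\tfrac12\pa_I(I^2\cI),\qquad h(\vt)=I\int_0^\pi\cL(x_>,v_>)\dd t,\qquad G(\vt)=I\big[\nu(x_-)(1+v_-)-\nu(x_+)(1-v_+)\big].
$$
For a thin shell on this orbit, these will be the delay of the shell, the delay of the ray and the gain of the ray, per period and per particle.

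\begin{lemma}\label{res}
There are an orbit $(I_*,L_*)$, contained in $\{x<1\}$, and numbers $\vt_-<\vt_+$ such that $h(\vt_-)>\Omega>h(\vt_+)$ and $G>0$ on $[\vt_-,\vt_+]$.
\end{lemma}
\pf Let $I$ be near $\sqrt2$ and $L\to0$. Then $\cos x\ge1/I$, so $x<1$. Put $v_0=\sqrt{1-I^{-2}}$. For small $x$ we have $v^2=v_0^2+O(L^2/x^2+x^2)$, and the pericentre is $\asymp L$. So, uniformly in $I$,
$$
\tfrac12I^2\cI=I^2\int\frac{\nu(1+v^2)}{|v|}\dd x=\Gamma(I)\log\frac1L+O(1),\qquad \Gamma(I)=\frac{I(2I^2-1)}{\sqrt{I^2-1}}.
$$
At $I=\sqrt2$ one computes $\Gamma'(I)/I=5/\sqrt2\approx3.54$. Apply the mean value theorem on a short fixed interval around $\sqrt2$. For each small $L$ it gives an $I$ with
$$
3.4<\frac{\Omega}{I\log(1/L)}<3.7.
$$
Now let $\vt_-=L^{0.95}$, $\vt_+=L^{0.75}$ and $\vt\in[\vt_-,\vt_+]$. For $C\vt\le|t|\le1/C$ the ray is outside, because $v_0<1$. For $|t|\le C\vt$ we have $x_>\gtrsim\vt$. Hence $h(\vt)/I=4\log(1/\vt)+O(1)$. This equals $3.8\log(1/L)+O(1)$ at $\vt_-$ and $3\log(1/L)+O(1)$ at $\vt_+$. Finally $x_\mp\sim v_0\vt/(1\pm v_0)$ and $v_\mp\to v_0$, so
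$$
G(\vt)\sim I\,\frac{(1+v_0)^2-(1-v_0)^2}{v_0\vt}=\frac{4I}\vt>0.
$$
Fix $L=L_*$ small enough.\qed

The last lemma describes how the beams amplify one another.

\begin{lemma}\label{rec}
Let $0<\gamma<1$, $0<\ka\le\gamma/10$ and $q=e^{-\gamma\ka/2}$. Let $\ka_{k,j}>0$, for $k\le K$ and $j\le J$, be nondecreasing in $j$ and satisfy
$$
\ka_{k+1,j}=q\,\ka_{k,j}\exp\Big(2\sum_{i\le j}g_{k,i}\Big),\qquad \gamma\ka_{k,i}\le g_{k,i}\le\gamma^{-1}\ka_{k,i}.
$$
Put $S_k=\sum_{j\le J}\ka_{k,j}$ and $T_k=\sum_{j<J}\ka_{k,j}$, and assume $S_k\le\ka$ for all $k$. Then $S_k<\ka$ for $k<K$, and $T_K\le CJ^Ce^{-K/C}$ with $C=C(\gamma,\ka)$.
\end{lemma}
\pf Since $2\sum_{i\le j}\ka_{k,i}\ka_{k,j}\ge S_k^2$, Jensen's inequality gives $S_{k+1}\ge qS_ke^{\gamma S_k}$. So $S_k=\ka$ would force $S_{k+1}>\ka$.

Next, $T_{k+1}\le qT_ke^{2T_k/\gamma}$. Once $T_k\le\gamma^2\ka/8$, it therefore decreases by a factor $e^{-\gamma\ka/4}$ at every later step. By monotonicity in $j$, and since $e^{-y}\le1-y/2$ on $[0,1]$,
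$$
\frac{T_{k+1}}{\ka_{k+1,J}}\le\frac1{\ka_{k,J}}\sum_{j<J}\ka_{k,j}\exp\Big(-2\gamma\sum_{j\le i<J}\ka_{k,i}\Big)\le\Big(1-\frac{\gamma T_k}2\Big)\frac{T_k}{\ka_{k,J}}.
$$
As $T_1/\ka_{1,J}\le J$ and $\ka_{k,J}\le\ka$, the threshold $\gamma^2\ka/8$ is reached within $C\log(2J)$ steps.\qed

\section{Formation of a trapped sphere}

Fix the orbit of Lemma \ref{res}. Small constants $d,\sigma,\gamma,\ka$ will be fixed in this order, and then $n\to\infty$. Until Proposition \ref{trap}, implicit constants do not depend on $\ka$. Put
$$
\mu=e^{-n},\quad w=n^{-14},\quad J=\lceil n^6/\mu\rceil,\quad K=n^2,\quad \ep=e^{-n^3},\quad E_0=\ep^{-K-2}.
$$
We call a quantity \emph{negligible} if it is $O(\ep^{1/3})$. Thus $e^{Cn^2}\ep^{1/2}$ is negligible, and a sum of $J$ negligible terms tends to zero.

Take $0\le\chi\in C_c^\infty(1,2)$ with $\int\chi=1$, and $\theta_0=\pi/3-(\vt_-+\vt_+)/2$. Our datum is
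\begin{equation}\label{data}
\begin{split}
f_0={}&\frac{\mu}{w^3}\,\chi\Big(\frac{\theta-\theta_0}w\Big)\chi\Big(\frac{I-I_*}w\Big)\chi\Big(\frac{L-L_*}w\Big)\\
&+\sum_{k=1}^{K+1}\frac{a_k}{\sigma\ep^kE_0^3}\,\chi\Big(\frac{\pi/3-x}{\ep^k}-2\Big)\chi\Big(\frac{-p}{E_0}\Big)\chi\Big(\frac L{\sigma\ep^kE_0}\Big).
\end{split}
\end{equation}
The first term is the driver, and the $k$-th term of the sum is \emph{beam $k$}. The amplitudes are $a_k=sq^k$ for $k\le K$ and $a_{K+1}=na_K$, with $q$ as in Lemma \ref{rec}. The parameter $s\ge0$ is chosen at the end. When $s=0$, the beams are regarded as test particles.

Let $\log\la_k(t)$ be the part of the change of $\log(A\Lambda)$ along $X$, during $[0,t]$, that comes from crossing the driver and the beams $1,\dots,k-1$. We call these the matter \emph{coarser} than beam $k$. Set
$$
\ell_k(t)=\ep^k/\la_k(t),\qquad \ka_k(t)=a_k\la_k(t)^2.
$$
These will be the width of beam $k$ and its ratio of mass to width.

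\emph{Period $j$} is the time interval in which $X+\pi/3\in[(j-1)\pi,j\pi]$, and $t_j$ is the time at which $X=(j-1)\pi$. We stop at the first time $t_*$ in period $J$ at which $\langle X\rangle=\ep^{1/2}\ell_K$, and we write $t_0=0$, $t_J=t_*$. Let $\ka_{k,j}$ be the maximum of $\ka_k$ over the elapsed part of period $j$. We work under the hypothesis
\begin{equation}\tag{H}
\sum_{j\le J}\ka_{k,j}\le\ka\quad(k\le K),\qquad \sum_{j<J}\ka_{K+1,j}\le\ka,\qquad \ka_{K+1,J}\le n.
\end{equation}

Let $\nn$ be the distribution of the driver in the variable $z$, normalized to have mass one. Bars denote means with respect to $\nn$, and $z_c=(\bar\theta,I_*,L_*)$. The label of a beam particle is $\Theta(t,\phi)$, where $\phi$ is its phase. A \emph{ray of level $k$} is one with $6\ep^{k+1}\le\Theta\le6\ep^k$; for $k=K+1$ we allow $0\le\Theta\le6\ep^k$. We make the bootstrap assumptions
\begin{itemize}
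\item[(B1)] $|z-z_c|\le d$ on the driver, $A\ge\frac12$, $\la_1\ge\frac12$, and $|\log(\la_{k+1}/\la_k)|\le1$;
\item[(B2)] $2\ep^k\le\Theta\le5\ep^k$ and $\frac12\le E/(E_0\la_k)\le4$ on beam $k$;
\item[(B3)] $|\log(\Lambda/\la_k)|\le\frac1{10}$ on rays of level $k$.
\end{itemize}
They hold strictly at $t=0$.

We record their consequences. By (B1), $\ell_{k+1}\asymp\ep\ell_k$. Since $\phi-X=\int_0^\Theta\dd\Theta'/\Lambda$, the particles of beam $k$ satisfy
\begin{equation}\label{loc}
\tfrac32\ell_k\le\phi-X\le6\ell_k,\qquad b\asymp\sigma\ell_k,\qquad x\gtrsim\sigma\ell_k,
\end{equation}
with absolute constants. Fix $\sigma$ so small that \eqref{meet} applies to a particle of beam $k$ paired with any finer particle or ray of higher level. Beam $k$ has $a_k\ep^k/E_0$ particles, $f$ is conserved, and $|p|\le2E$. Hence its density and its total energy satisfy
\begin{equation}\label{dens}
\varrho_k\les\ka_k,\qquad M_k\asymp\ka_k\ell_k.
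\end{equation}
The driver has density $O(\mu w^{-3})$. In period $J$, the last beam stays in $x\gtrsim\ep^{-1/2}\ell_{K+1}$. Summing over the beams, we obtain
\begin{equation}\label{crude}
m/x\les\ka,\qquad \varrho\les n^2,\qquad \beta\ge e^{-Cn^2}.
\end{equation}
By \eqref{cross}, $\log\la_1$ varies by $O(\mu)$ during a period. So by (B1), each $\la_k$ varies by at most a factor $e^{Cn^2}$ during a period.

We first show that the driver stays concentrated and keeps the reference ray locked behind it.

\begin{proposition}\label{driver}
Assume (H) and (B1)--(B3) up to some time $t\le t_*$. Then, up to that time, $|z-z_c|\le d/2$ on the driver, $t_j\le4j$, and
$$
\log\la_1(t_j)-\log\la_1(t_{j-1})\ge\mu/C.
$$
\end{proposition}
\pf \emph{Step 1: averaging.} Expanding in $m$ and $\log\beta$, we find on the driver
$$
\beta E=I-\mu\int\cV\,\dd\nn'+\mathcal R,\qquad\text{so that}\qquad \dot z=\mu\int\nabla^\sharp\cV\,\dd\nn'-\nabla^\sharp\mathcal R,
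$$
where $\nabla^\sharp=(\pa_I,-\pa_\theta,0)$. The driver contributes $O(\mu^2w^{-3})$ to $\nabla\mathcal R$. The beams have total energy $O(\ep)$ and cross the driver in a time $O(\ep)$ per particle. So their contribution is negligible after integration over a time $\pi$. In particular, $z$ changes by $O(\mu w^{-3})$ in such a time.

By \eqref{dec}, $\nabla^\sharp\cV=P+\pa_tQ$, where $P$ and $Q$ are bounded, periodic, and smooth on each side of $x=x'$. By conservation of $f$,
$$
\nn\{|x'-x|\le\delta\}\les\delta w^{-3}.
$$
Hence $\int P\,\dd\nn'$ and $\int Q\,\dd\nn'$ change by $O(\delta w^{-3})$ when all particles move by at most $\delta$ in $z$. The same holds for $\int\nabla W\dd\nn'$. We may thus freeze the particles over one period. The term $\pa_tQ$ then integrates to zero, and
\begin{equation}\label{avg}
z(t+\pi)-z(t)=\mu\int\nabla^\sharp W(z,z')\,\dd\nn'+O(\mu^2w^{-6}).
\end{equation}

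\emph{Step 2: the mean width.} Over one period, the first-order change of $\iint W\dd\nn\,\dd\nn'$ vanishes, because $\nabla\cdot$ and $\nabla^\sharp\cdot$ of the same function are orthogonal. The first-order change of $\bar I$ vanishes too, because $W$ is symmetric and invariant under translation in $\theta$. Both quantities therefore change by $O(\mu^2w^{-9})$ per period, and by less than $w$ in total. Each $L$ is conserved. Put $\Delta=\iint|z-z'|\dd\nn\,\dd\nn'$. Lemma \ref{kernel} and Taylor's formula give
$$
\iint W=\bar I^2\cI(\bar I,\bar L)+O(d\Delta)-\iint D,\qquad \iint D\asymp\Delta.
$$
For small $d$ it follows that $\Delta\les w$, and hence $\int|z-z_c|\dd\nn\les w$. Now average \eqref{avg}, symmetrize in $z,z'$, and use the bound on $(\pa_I+\pa_{I'})D$. This gives
\begin{equation}\label{centre}
\bar\theta(t+\pi)-\bar\theta(t)=\mu\Omega+O(\mu w).
\end{equation}

\emph{Step 3: the support.} Let $\Psi(z)=W(z,z_c)-\Omega I$. By the definition of $\Omega$,
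$$
\Psi(z_c)-\Psi(z)=D(z,z_c)+O(|z-z_c|^2+w).
$$
So there is a fixed $d'\ll d$ such that $\Psi$ must fall by $\gtrsim d$ while a particle travels from $|z-z_c|=d'$ to $|z-z_c|=d/2$. In this range, the H\"older bound and Step 2 turn \eqref{avg} into
$$
z(t+\pi)-z(t)=\mu\nabla^\sharp W(z,z_c)+O(\mu\sqrt w).
$$
By \eqref{centre}, the first-order change of $\Psi$ over a period is
$$
\mu\,\pa_\theta W(\pa_IW-\Omega)-\mu(\pa_IW-\Omega)\pa_\theta W=0.
$$
The total change is thus $O(J\mu\sqrt w)=O(1/n)$, and no particle reaches distance $d/2$.

\emph{Step 4: the ray.} We have $t_{j+1}-t_j=\int\dd X/c$. To first order, the driver contributes $\int\cL(x_>,v_>)E'\dd N'$ to $1/c-1$. The beams contribute at most $e^{Cn^2}\sum_k\ell_k/(x+\ell_k)$, which has a negligible integral. In particular $t_j\le4j$. The ray crosses the driver transversally. So Step 2 and \eqref{centre} show that the lag $\vt_j=t_j-(j-1)\pi-\bar\theta(t_j)$ satisfies
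$$
\vt_{j+1}-\vt_j=\mu\big(h(\vt_j)-\Omega+o(1)\big),\qquad \vt_1=\tfrac12(\vt_-+\vt_+)+o(1).
$$
By Lemma \ref{res}, $\vt_j$ stays in $[\vt_-,\vt_+]$. By \eqref{cross}, $\log\la_1$ then increases by $\mu(G(\vt_j)+o(1))\ge\mu/C$ between $t_j$ and $t_{j+1}$. Before $t_1$ there is only an inward crossing, which gives the same lower bound.\qed

Next we show that each beam is carried passively by the coarser matter.

\begin{proposition}\label{beams}
Let $\ka$ be small and $n$ large. As long as (H) holds and $t\le t_*$, the solution exists and satisfies (B1)--(B3). Moreover $\ka_{k,j}=\ka_k(t_j)$ is nondecreasing in $j$. For $k\le K$, the increment $g_{k,j}$ of $\log(\la_{k+1}/\la_k)$ over $[t_{j-1},t_j]$ satisfies
\begin{equation}\label{gain}
\gamma\ka_{k,j}\le g_{k,j}\le\gamma^{-1}\ka_{k,j},
\end{equation}
with $\gamma$ independent of $\ka$ and $n$.
\end{proposition}
\pf Assume (B1)--(B3). Consider a particle of beam $k$ or a ray of level $k$, during period $j$ or an initial part of it. For a ray, $E$ stands for $A\Lambda$. Coarser matter lies in $x\gtrsim\ell_k/\ep$. In particular, $\la_k$ is constant while our trajectory is in the \emph{central zone} $x\le\ep^{-1/2}\ell_k$.

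\emph{Step 1: coarser matter changes $\log E$ and $\log\la_k$ equally.} Take a particle of beam $l<k$. By \eqref{meet}, our trajectory and $X$ cross it equally often and in the same direction, at places where $\sin2x\asymp\ell_l$. Corresponding crossing times differ by at most $e^{Cn^2}\ell_k$. By \eqref{Edot}, \eqref{vdot} and \eqref{crude}, the quantities $\log E'$, $v'$, $\log\nu$ and $\log A$ vary along that particle at a rate $O(n^2/\ell_l)$. The speed of our trajectory there is $1-O(\ell_k^2/\ell_l^2)$. So the two weights \eqref{cross}, integrated over beam $l$, differ by at most $e^{Cn^2}\ep$. The crossings that only one of the two has completed at a given time obey the same bound. For the driver the argument is identical, with $\ell_l$ replaced by $1$. The total discrepancy is negligible.

\emph{Step 2: finer beams.} A particle of beam $k$ meets each finer particle twice per period, transversally, where $x\gtrsim\ell_k$. The effect on $\log E$ is $O(\sum_{l>k}M_l/\ell_k)$, which is negligible. The same holds for a ray of level $k$ and the beams $l\ge k+2$. Such a ray meets each particle of beam $l\in\{k,k+1\}$ at most three times per period, where $x\gtrsim\sigma\ell_l$. By \eqref{dens} this contributes $O(\ka_{l,j})$. For $(l,j)=(K+1,J)$ we have $x\gtrsim\ep^{-1/2}\ell_l$, and the contribution is negligible.

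For a particle of beam $k$ we must also compare $\dot\phi$ with $c(t,\phi)$. We use \eqref{ph2}, and we integrate \eqref{cx} over the segment from $\langle\phi\rangle$ to $x$, whose length is bounded in \eqref{ph1}. On that segment $\beta$ varies by a bounded factor. Finer beams lie on it only while $\sin2x\asymp\ell_k$, and they cross the particle transversally. So the part of $\dot\phi-c(t,\phi)$ due to finer beams has time integral at most $e^{Cn^2}\sum_{l>k}M_l$, a negligible multiple of $\ell_k$. Apart from that part, $\dot\phi\asymp\beta$ by \eqref{ph2}, so we may replace $\beta\,\dd t$ by $\dd\phi$ below.

\emph{Step 3: the action of beam $k$ on itself.} Two of its particles at the same $x$ can have opposite velocities only if $\sin2x\les\ell_k$. Hence, by \eqref{ph1}, they always satisfy $|v-v'|\les\ell_k^2/\sin^22x$. By \eqref{Edot} and \eqref{dens}, beam $k$ contributes
$$
O\big(\beta\ka_k\ell_k^2x^{-3}\big)\ \text{ to }\dot E/E,\qquad\text{and}\qquad O\big(\beta\ka_k\ell_k^2x^{-2}\big)\ \text{ to }\dot\phi-c(t,\phi).
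$$
The second bound is obtained as in Step 2. Recall that $x\asymp\langle\phi\rangle+\ell_k$, and note that
$$
\frac{\dd}{\dd t}\Theta(t,\phi)=\Lambda\,\big(\dot\phi-c(t,\phi)\big),\qquad \Lambda\ell_k\asymp\ep^k.
$$
Integration over the central zone shows that $\log E$ and $\Theta/\ep^k$ change by $O(\ka_{k,j})$. Outside the central zone the integrals are negligible. This also covers the last beam in period $J$. Coarser matter contributes $O(\beta n^2\ell_k^2x^{-2})$ to $\dot\phi-c(t,\phi)$, and only where $x\gtrsim\ell_k/\ep$. Its effect on $\Theta/\ep^k$ is negligible as well.

\emph{Step 4: conclusion.} Sum over $j$ and use (H). The quantities $\log(E/\la_k)$ and $\Theta/\ep^k$ change by $O(\ka)+o(1)$ in total. So does $\log(\la_{k+1}/\la_k)$, by \eqref{cross} and \eqref{dens}. Also $A=1-O(\ka)$. With Proposition \ref{driver}, this improves (B1)--(B3) when $\ka$ is small. Since $\la_k$ is finite on bounded time intervals, Lemma \ref{lwp} continues the solution.

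Within period $j$, the ray $X$ passes inward through matter only before $t_j$, and outward only after $t_j$. Hence $\ka_{k,j}=\ka_k(t_j)$. It meets beam $k\le K$ just before $t_j$, at $x\asymp\ell_k$ and with $v'>0$. By \eqref{cross} and \eqref{dens}, the gain there is $\asymp M_k/\ell_k\asymp\ka_{k,j}$. At the preceding turn near infinity, $\nu\asymp\ell_k^3$, so the loss there is $o(\ka_{k,j-1})$. Now $\ka_{1,j}$ is nondecreasing in $j$ by Proposition \ref{driver}. Induction on $k$ gives both \eqref{gain} and the monotonicity of $\ka_{k,j}$.\qed

We now fix $\ka\le\gamma/10$, and from here on constants may depend on it.

\begin{proposition}\label{trap}
Assume (H) up to $t_*$, and $\ka_{K+1,J}\asymp n$. Then the future Cauchy development of $\{t=t_*\}$ contains a trapped sphere.
\end{proposition}
\pf Put $\ell=\ell_{K+1}(t_*)$ and $E_1=E_0\la_{K+1}(t_*)$. At time $t_*$ the last beam is ingoing and lies in $R\le r\le R+C\ell$, where $R\asymp\ep^{-1/2}\ell$. There is no other matter in $r\le3R$. Its total energy is $M\asymp n\ell$, and it satisfies
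$$
E\asymp E_1,\qquad 1\le L\les\ell E_1,\qquad \sup f\cdot\sup L\les nE_1^{-2}.
$$
In the development of the ball $r\le3R$, write $g=-\Sigma\,\dd\xi\,\dd\eta+r^2\dd\omega^2$, with $\eta=-\xi=r$ on the initial slice. Put
$$
V=1+r^2-2m/r=-4r_\xi r_\eta/\Sigma.
$$
The region $\eta\le R$ is AdS. Let $r_0(\xi)=r(\xi,R)$, and define $\xi_*$ by $r_0(\xi_*)=M/4$. Let $\mathcal D$ be the part of $\{\xi\le\xi_*,\ R\le\eta\le2R\}$ to the future of the slice. Raychaudhuri's equation gives $r_\xi<0$.

Suppose that there is no trapped sphere. Then $r_\eta\ge0$, so $M/4\le r\le2R$, $m\ge0$ and $0\le V\le2$. By Lemma \ref{ext}, the solution exists on all of $\mathcal D$.

Dots now denote derivatives in proper time. For a particle let $e=-2r_\xi\dot\xi$ and $y=(1+L^2/r^2)/e$. On the initial slice $e=E(1-v)$. We have
$$
E=\tfrac12(e+Vy),\qquad \dot r=\tfrac12(Vy-e),\qquad \dot\eta=-2r_\xi y/\Sigma.
$$
With $\pa_r$ taken at fixed $m$, the geodesic and Einstein equations give the following covariant form of \eqref{Edot} and \eqref{vdot}:
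\begin{equation}\label{edot}
\dot e=\tfrac12\pa_r\big[V(1+L^2/r^2)\big]-\frac e{2r}\int y'(ye'-y'e)f'\,\frac{\dd e'}{e'}\dd L'.
\end{equation}
If $\dd N'$ counts the particles crossing a null cone, they also give
\begin{align}
&\dd\log(-r_\xi/\Sigma)=\frac{y'}r\dd N'&&\text{on ingoing cones},\label{in}\\
&\dd\log(-r_\xi)\ge-\frac{y'}r\dd N',\qquad \dd m=E'\dd N'&&\text{on outgoing cones}.\label{out}
\end{align}
In \eqref{out} we dropped the term $-\Sigma\,\pa_rV\dd\eta/(4r_\xi)$, which is nonnegative.

Assume that $e$ stays within a factor $2$ of its initial value on every particle. Then $y\les E_1\ell^2/r^2$, and $-\dot r\asymp E_1$ because $r\gtrsim n\ell$. By \eqref{edot}, the change of $\log e$ is at most
$$
C\int_{M/4}^\infty\Big(\frac{\ell^2}{r^3}+\frac{n\ell^4}{r^5}\Big)\dd r\les n^{-2}.
$$
So the assumption holds throughout $\mathcal D$.

On any cone, $\int y'r^{-1}\dd N'\les M\ell^2/r_1^3\les n^{-2}$, where $r_1$ is the least radius on the relevant segment. By \eqref{in}, $-r_\xi/\Sigma\asymp1$. Hence $\eta$ increases along a particle by at most $C\int_{M/4}^\infty\ell^2r^{-2}\dd r\les\ell$. Therefore every particle reaches the cone $\xi=\xi_*$ inside $\mathcal D$.

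At $\xi=-R$, all particles have $r-r_0\les\ell$. For $\xi\ge-R$, \eqref{out} compares $r_\xi(\xi,\eta)$ with $r_\xi(\xi,R)$ and gives
$$
\dot r-\dot r_0\le\tfrac12Vy+Ce\,\frac{M\ell^2}{r_0^3}\les E_1\Big(\frac{\ell^2}{r^2}+\frac{M\ell^2}{r_0^3}\Big).
$$
As long as $r\le2r_0$, integration gives $r-r_0\les\ell$, so this condition persists. All particles thus cross $\xi=\xi_*$ at $r\le M/4+C\ell\le M/3$. They do so with $E\ge e/2$, which is at least a third of their energy at time $t_*$. By \eqref{out}, $m\ge M/3$ at the last crossing. There $V\le r^2-1<0$, a contradiction.\qed

\noindent{\bf Proof of Theorem \ref{main}}\quad
Call $s\ge0$ admissible if the solution with datum \eqref{data} exists up to $t_*$ and satisfies (H). By Proposition \ref{beams}, $s=0$ is admissible. By Proposition \ref{driver}, every admissible $s$ satisfies
\begin{equation}\label{small}
sq\,e^{n^6/C}\le\ka_{1,J}\le\ka.
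\end{equation}
Let $s_*$ be the supremum of the $s$ for which all of $[0,s]$ is admissible. The bounds (B1)--(B3) are uniform in $s$, so Lemma \ref{lwp} shows that $s_*$ is admissible. The time $t_*$ and the numbers $\ka_{k,j}$ depend continuously on $s$. Hence $s_*>0$, and at $s=s_*$ one of the inequalities in (H) is an equality.

By \eqref{gain}, Lemma \ref{rec} applies. It shows that the inequalities with $k<K$ are strict. Since $K=n^2$ and $\log J\le2n$, it also shows that
$$
\sum_{j<J}\ka_{K,j}\le e^{-n^2/C}.
$$
Moreover $n\ka_{K,j}\le\ka_{K+1,j}\le2n\ka_{K,j}$. So both inequalities for the last beam are strict as well. It follows that $\sum_{j\le J}\ka_{K,j}=\ka$. Therefore $\ka_{K,J}\ge\ka/2$ and $\ka_{K+1,J}\asymp n$. Proposition \ref{trap} yields a trapped sphere, and $t_*\le4J\les n^6e^n$.

It remains to estimate the datum. The driver has $\|\cdot\|_k$-norm at most $C_k\mu w^{-3-k}$. For the beams, each derivative or weight costs at most $e^{Cn^5}$, while $a_l\les ne^{-n^6/C}$ by \eqref{small}. Hence
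$$
\|f_0\|_k\le C_k\,n^{14(k+3)}e^{-n}+C_k\,e^{C(k+1)n^5-n^6/C}\le C_k\,n^{C_k}e^{-n}.
$$
Finally, the spatial support of $f_0$ lies between half the pericentre of the orbit $(I_*,L_*)$ and $\pi/3$.\qed

\end{document}
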